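\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\cat}{\operatorname{cat}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}

\title[On the homotopy groups of finite complexes]
{On the homotopy groups of finite complexes with arbitrary
fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We remove the hypothesis of simple connectivity from Serre's theorem:
a connected finite complex is aspherical or has infinitely many
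non-trivial homotopy groups. The main step is a theorem about groups.
A group which acts freely and cocompactly on a connected complex with
finite dimensional rational homology has finite rational
cohomological dimension.
\end{abstract}

\maketitle

\section*{Introduction}

By a theorem which goes back to Serre in 1953~\cite{Serre}, a simply
connected finite $CW$-complex is contractible or has non-trivial
homotopy groups in arbitrarily high degrees. Thirty years later
McGibbon and Neisendorfer~\cite{MN}, building on Miller's
work~\cite{Miller}, found $p$-torsion in infinitely many homotopy
groups of any simply connected, finite dimensional complex with
non-trivial mod $p$ homology. Weaker finiteness conditions were then
introduced by Lannes and Schwartz~\cite{LS} and by Dwyer and
Wilkerson~\cite{DW}. In 2005 Castellana, Crespo, and
Scherer~\cite{CCS} turned to spaces with a fundamental group. They
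showed that for several families of groups the $p$-completed
classifying space obeys an alternative: it is aspherical, or
infinitely many of its homotopy groups are non-trivial.

These are theorems at a prime, and they do not decide whether the same
alternative holds for all finite complexes. The universal cover of a
finite complex is finite dimensional, but this is not enough: the
rational $3$-sphere is a $4$-dimensional $K(\Q,3)$.
Casacuberta~\cite{Cas} studied finite dimensional complexes with
finitely many non-trivial homotopy groups, and raised the question
whether the finite ones are all aspherical. We know of no earlier
answer. We prove that they are, whatever the fundamental group.

\medskip
\noindent
\textbf{Theorem~\ref{thm main}.}
{\it Let $X$ be a connected finite $CW$-complex. Then $X$ is aspherical
or has infinitely many non-trivial homotopy groups. More precisely,
exactly one of the following holds:
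\begin{itemize}
\item[(1)] $X$ is aspherical,
\item[(2)] for some prime $p$, infinitely many homotopy groups of $X$
contain $p$-torsion,
\item[(3)] the groups $\pi_nX$, $n\geq 2$, are rational vector spaces,
infinitely many of them are non-zero, and $H_*(\widetilde X;\Q)$ is
infinite dimensional.
\end{itemize}}

\medskip

We do not know whether case (3) occurs. The typical situation we have
to exclude is a free and cocompact action of a group $G$ on a rational
sphere. A spectral sequence argument does this when the rational
cohomological dimension $\cd_\Q G$ is finite. The difficulty is that
the Euler class could make the rational cohomology of $G$ periodic
instead. Talelli conjectured that a torsion free group with eventually
periodic cohomology has finite cohomological dimension, and this is
known in Kropholler's class ${\scriptstyle\mathbf H}\mathfrak F$,
see~\cite{MiT,Tal}. Our second theorem contains the rational and
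cocompact version of that conjecture, for all groups.

\medskip
\noindent
\textbf{Theorem~\ref{thm groups}.}
{\it Let $Y\to X$ be a connected regular covering, with group $G$, of a
finite complex of dimension $m$. Assume that $H_*(Y;\Q)$ is finite
dimensional, with top degree $d$. Then $G$ is of type $FP$ over $\Q$
and $\cd_\Q G\leq m-d$.}

\medskip

The proof has two halves. We build a free resolution of $\Q$ whose
$n$-th term is carried by simplices of length $O(n)$ in the word metric
of $G$. We also show that for large $n$ such simplices carry no
rational cohomology (Theorem~\ref{thm vanishing}). The reason is that
they are only exponentially many, while each has volume comparable to
$1/n!$.

That small volume yields covers of small multiplicity is a principle
due to Gromov~\cite{Gromov}, Guth~\cite{Guth}, Papasoglu~\cite{Pap},
and Nabutovsky~\cite{Nab}. Braun and Sauer~\cite{BS} made such covers
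equivariant by letting them depend on a random parameter. The idea of
applying this principle to cycles of high degree carried by few
simplices is not ours either. We remember it, without having been able
to check the source, from a 2026 preprint of OpenAI on the Bass trace
conjecture. We use no statement from that text and prove
Theorem~\ref{thm vanishing} in full. Our covers come from the
exponential shifts of Miller, Peng, and Xu~\cite{MPX} and from the
local lemma, two tools of a kind combined for graphs of polynomial
growth by Bernshteyn and Yu~\cite{BY}.

\section{Short simplices}
\label{sec short}

In this section and the next, $G$ is a finitely generated group with
word length $|g|$ and left invariant metric $\rho(x,y)=|x^{-1}y|$. We
choose an integer $a\geq2$ such that balls of integer radius $r$ have
at most $a^r$ elements. A \emph{$j$-simplex} is a tuple
$\sigma=(g_0,\dots,g_j)\in G^{j+1}$, and its \emph{length} is
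$$
\ell(\sigma)=\rho(g_0,g_1)+\dots+\rho(g_{j-1},g_j).
$$
Fix integers $c,n\geq1$ and put $L=cn$. We call \emph{short} the
$n$-simplices of length at most $L$. Our aim is to cover them by random
Voronoi cells, no $n+1$ of which meet. Everything rests on the
following estimate, which does not depend on the number of cells.

\begin{Lem}
\label{lem ties}
Let $U\subset\R^n$ be compact and let $(A_x)_{x\in N}$ be a finite
family of affine functions on $\R^n$ with
$|\partial A_x/\partial u_i|\leq b_i$. Let $(\xi_x)_{x\in N}$ be
independent random variables with density $\beta e^{-\beta s}$ on
$[0,\infty)$. The probability that, at some point $u\in U$, the maximum
of $\xi_x-A_x(u)$ is attained by at least $n+1$ indices $x$ is at most
$$
\beta^n\,n^{n/2}\,b_1\cdots b_n\,\vol(U).
$$
\end{Lem}

\begin{proof}
For $T\subset N$ with $n+1$ elements, let $E_T$ be the event that there
is $(s,u)\in\R\times U$ with $\xi_x=s+A_x(u)$ for $x\in T$ and
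$\xi_x\leq s+A_x(u)$ for $x\notin T$. We have to bound
$\sum_T\PP(E_T)$. Let $J_T$ be the absolute value of the Jacobian of
the affine map $(s,u)\mapsto(s+A_x(u))_{x\in T}$. Hadamard's
inequality, applied to the columns, gives
$$
J_T\leq J:=(n+1)^{(n+1)/2}\,b_1\cdots b_n.
$$
Write $p_x=\PP(\xi_x>s+A_x(u))$ and let $q_x$ be the density of $\xi_x$
at $s+A_x(u)$. If $J_T=0$, the event $E_T$ has probability zero.
Otherwise we change variables. In both cases
$$
\PP(E_T)=J_T\int_U\int_\R\ \prod_{x\in T}q_x\prod_{x\notin T}(1-p_x)
\,ds\,du.
$$
Now $q_x\leq\beta p_x$. We use this for all $x\in T$ but one, and
average over the exception $y$:
$$
\PP(E_T)\leq\frac{\beta^nJ}{n+1}\int_U\ \sum_{y\in T}\int_\R
q_y\prod_{x\in T\setminus\{y\}}p_x\prod_{x\notin T}(1-p_x)\,ds\,du.
$$
For fixed $u$ the inner integral is the probability that the $n$
largest of the numbers $\xi_x-A_x(u)$ are those indexed by
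$T\setminus\{y\}$, and that the next one is indexed by $y$. The sum of
these probabilities over all pairs $(T,y)$ is at most~$1$. Hence
$\sum_T\PP(E_T)\leq\beta^nJ\vol(U)/(n+1)$, and we conclude with
$(n+1)^{n-1}\leq n^n$.
\end{proof}

Let $\Omega=[0,L]^G$, on which $G$ acts by
$(g\omega)_x=\omega_{g^{-1}x}$. Given $\omega\in\Omega$, a simplex
$\sigma=(g_0,\dots,g_j)$ of any dimension, and $x\in G$, we define an
affine function on the standard simplex $\Delta^j$ by
$$
f_x(t)=\omega_x-\sum_{i=0}^j t_i\,\rho(x,g_i).
$$
The triangle inequality gives
\begin{equation}
\label{eq far}
-\rho(x,g_0)-\ell(\sigma)\ \leq\ f_x(t)\ \leq\
L-\rho(x,g_0)+\ell(\sigma).
\end{equation}
In particular $f_x<f_{g_0}-1$ as soon as
$\rho(x,g_0)>L+2\ell(\sigma)+1$. We say that $x$ is
\emph{$\epsilon$-leading} at $t$ if $f_x(t)\geq f_y(t)-\epsilon$ for
all $y\in G$.

For a short simplex $\sigma$ and $0\leq\epsilon\leq1$, let
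$E_\sigma(\epsilon)\subset\Omega$ be the set of those $\omega$ for
which at least $n+1$ elements of $G$ are $\epsilon$-leading at one and
the same point of $\Delta^n$. Let $N_\sigma$ be the ball of radius $4L$
around $g_0$. It contains all $1$-leading elements, so
$E_\sigma(\epsilon)$ is a closed set which depends only on the
coordinates in $N_\sigma$. Two short simplices are \emph{adjacent} if
their balls meet.

Put $\beta=16\log a$. Let $\PP$ be the law on $\Omega$ of
$(\min(\xi_x,L))_{x\in G}$, where the $\xi_x$ are independent with
density $\beta e^{-\beta s}$.

\begin{Lem}
\label{lem rare}
A short simplex is adjacent to at most $D=a^{11L}$ short simplices,
itself included. If $n$ is large enough, depending only on $a$ and $c$,
there is $0<\epsilon\leq1$ such that
$\PP(E_\sigma(\epsilon))\leq1/(eD)$ for every short $\sigma$.
\end{Lem}

\begin{proof}
The first vertex of an adjacent simplex lies in a ball of radius $8L$.
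There are $\binom{L+n}{n}\leq4^L\leq a^{2L}$ choices for the distances
between consecutive vertices, and then at most $a^L$ choices for the
other vertices. This proves the first claim, and shows that the short
simplices form finitely many orbits.

Let $\sigma$ be short. The coordinates $u_i=t_i+\dots+t_n$ identify
$\Delta^n$ with the set $\{1\geq u_1\geq\dots\geq u_n\geq0\}$, of
volume $1/n!\leq(e/n)^n$, and
$$
\sum_{i=0}^nt_i\,\rho(x,g_i)=\rho(x,g_0)+
\sum_{i=1}^nu_i\bigl(\rho(x,g_i)-\rho(x,g_{i-1})\bigr).
$$
So Lemma~\ref{lem ties} applies with $N=N_\sigma$ and
$b_i=\rho(g_{i-1},g_i)$. We have $b_1\cdots b_n\leq c^n$ by the
inequality of arithmetic and geometric means. The probability that
$\xi_x\geq L$ for some $x\in N_\sigma$ is at most
$a^{4L}e^{-\beta L}=a^{-12L}$. Therefore
$$
D\cdot\PP(E_\sigma(0))\leq
\Bigl(\frac{a^{11c}\,e\,\beta\,c}{\sqrt n}\Bigr)^n+a^{-cn},
$$
which is less than $1/e$ for large $n$. Since $\Delta^n$ is compact and
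$N_\sigma$ is finite, the sets $E_\sigma(\epsilon)$ decrease to
$E_\sigma(0)$ as $\epsilon$ tends to $0$. As there are finitely many
orbits, a single $\epsilon>0$ works for all $\sigma$.
\end{proof}

The Lov\'asz local lemma now provides a point of $\Omega$ outside all
the sets $E_\sigma(\epsilon)$. We need an invariant measure on such
points, and we get it from the algorithmic form of the lemma. The
statement below is the case of constant weights $1/D$ in the theorem of
Moser and Tardos.

\begin{Thm}\cite[Theorem~1.2]{MoT}
\label{thm MT}
Consider finitely many events determined by a finite family of
independent random variables, and let $D\geq2$. Assume that each event
has probability at most $1/(eD)$ and shares variables with at most
$D-1$ others. Sample the variables and, as long as some event holds,
choose one which holds and resample the variables on which it depends.
Whatever the rule of choice, the expected number of times a given event
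is chosen is at most $1/(D-1)$. \hfill{\qed}
\end{Thm}

The passage to an invariant statement is a known device,
compare~\cite{Ber}.

\begin{Prop}
\label{prop measure}
Let $n$ and $\epsilon$ be as in Lemma~\ref{lem rare}. There is a
$G$-invariant Borel probability measure $\mu$ on $\Omega$ such that
$\mu(E_\sigma(\epsilon))=0$ for every short $\sigma$.
\end{Prop}

\begin{proof}
Write $E_\sigma=E_\sigma(\epsilon)$. Take independent configurations
$\omega^0,\omega^1,\dots$ of law $\PP$ and, independently, one fair
coin for each short simplex and each $j\geq1$. We start from $\omega^0$
and proceed in rounds. In round $j$, a short simplex is
\emph{selected} if its $j$-th coin shows heads and the $j$-th coins of
all other adjacent simplices show tails. If $\sigma$ is selected and
the current configuration lies in $E_\sigma$, we \emph{resample}
$\sigma$: the coordinates on which $E_\sigma$ depends are replaced by
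those of $\omega^j$. Selected simplices have disjoint balls, so these
instructions are compatible.

Fix $\sigma$ and an integer $T$. Run a second process on the same
random data, in which only the finitely many simplices at distance at
most $T$ from $\sigma$ in the adjacency graph may be resampled. By
induction on $j\leq T$, the two configurations agree after round $j$ on
$N_\tau$ for all $\tau$ at distance at most $T-j$ from $\sigma$. Hence
$\sigma$ is resampled equally often in both processes during the first
$T$ rounds. Once the coins are fixed, the second process is the
beginning of a run of the algorithm of Theorem~\ref{thm MT}. The
expected number of these resamplings is thus at most $1/(D-1)$, for
every~$T$.

It follows that, almost surely, each simplex is resampled only finitely
often. An element of $G$ lies in finitely many balls $N_\sigma$, so
each coordinate is eventually constant. Let $\mu$ be the law of the
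limit. It is invariant because the whole construction is equivariant.
In each round $\sigma$ is selected with probability at least $2^{-D}$,
independently of the other rounds, so it is almost surely selected
infinitely often. If the limit were in $E_\sigma$, then $\sigma$ would
be resampled infinitely often. Therefore $\mu(E_\sigma)=0$.
\end{proof}

\section{The vanishing theorem}
\label{sec vanishing}

Let $B$ be the standard free resolution of the trivial $\R G$-module
$\R$. The vector space $B_j$ has the $j$-simplices as a basis, and the
differential is the alternating sum of the faces. We turn each
$\omega\in\Omega$ into a chain map by means of Whitney forms, and then
take the average.

\begin{Thm}
\label{thm vanishing}
Let $G$ be a finitely generated group and $c\geq1$ an integer. For
every large enough $n$ there is an augmentation preserving chain map of
$\R G$-modules $\phi\colon B\to B$ which vanishes on all $n$-simplices
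of length at most $cn$.
\end{Thm}

\begin{proof}
Let $n$, $\epsilon$, and $\mu$ be as in Proposition~\ref{prop measure}.
Choose a smooth function $\chi\colon\R\to[0,1]$ equal to $0$ on
$(-\infty,-\epsilon]$ and to $1$ on $[0,\infty)$. For
$\omega\in\Omega$ and a $j$-simplex $\sigma$, define functions on
$\Delta^j$ by
$$
\psi_x=\prod_{y\in G}\chi(f_x-f_y),\qquad
\lambda_x=\psi_x\Big/\sum_{y\in G}\psi_y .
$$
By \eqref{eq far}, $\psi_x$ is zero for $x$ outside a finite set which
depends on $\sigma$ but not on $\omega$. For a given $x$, all but
finitely many factors of $\psi_x$ are identically $1$, again uniformly
in $\omega$. The denominator is at least $1$, since $\psi_x(t)=1$ when
$f_x(t)$ is maximal. So the $\lambda_x$ form a finite partition of
unity, smooth in $t$ and in finitely many coordinates of $\omega$.
Their restrictions to a face of $\Delta^j$ are the functions attached
to the corresponding face of $\sigma$. We set
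$$
\phi_\omega(\sigma)=\sum_{(x_0,\dots,x_j)\in G^{j+1}}
\Bigl(\int_{\Delta^j}\lambda_{x_0}\,d\lambda_{x_1}\wedge\dots\wedge
d\lambda_{x_j}\Bigr)\,(x_0,\dots,x_j).
$$

Since $\sum\lambda_x=1$, the map $\phi_\omega$ preserves the
augmentation. Let us compute the coefficient of $(y_0,\dots,y_{j-1})$
in $\partial\phi_\omega(\sigma)$. The faces of index $i\geq1$
contribute nothing because $\sum d\lambda_x=0$, and the face of index
$0$ contributes
$$
\int_{\Delta^j}d\lambda_{y_0}\wedge\dots\wedge d\lambda_{y_{j-1}}=
\int_{\partial\Delta^j}\lambda_{y_0}\,d\lambda_{y_1}\wedge\dots\wedge
d\lambda_{y_{j-1}}.
$$
This is the coefficient of the same simplex in
$\phi_\omega(\partial\sigma)$. Thus $\phi_\omega$ is a chain map.

Suppose now that $\sigma$ is short and
$\omega\notin E_\sigma(\epsilon)$, and let $t\in\Delta^n$. If $x$ is
not $\epsilon$-leading at $t$, then $\lambda_x$ vanishes near $t$. So
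at most $n$ of the functions $\lambda_x$ are non-zero near $t$. Their
sum is $1$, hence their differentials at $t$ span a space of dimension
at most $n-1$. All the $n$-forms in the definition of
$\phi_\omega(\sigma)$ vanish, and $\phi_\omega(\sigma)=0$.

Finally, as $\omega$ varies, $\phi_\omega(\sigma)$ moves continuously
in a finite dimensional subspace of $B_j$. We can therefore define
$\phi(\sigma)=\int_\Omega\phi_\omega(\sigma)\,d\mu(\omega)$. This is an
augmentation preserving chain map which vanishes on short simplices. It
is equivariant because
$\phi_{g\omega}(g\sigma)=g\,\phi_\omega(\sigma)$ and $\mu$ is
invariant.
\end{proof}

\begin{Ex}
The averaging requires characteristic zero. If $G=\Z/p$ is generated by
all its elements, every $n$-simplex has length at most $n$, while
$H^n(G;\F_p)$ is non-zero for all $n$.
\end{Ex}

\section{Resolutions of linear weight}
\label{sec resolutions}

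To apply Theorem~\ref{thm vanishing} we need a resolution which is
carried by short simplices. All complexes in this section are
non-negatively graded. A \emph{based} complex is a complex of free
$\Q G$-modules with a chosen homogeneous basis. A \emph{weight} on it
assigns a number $w(e)\geq0$ to each basis element $e$ in such a way
that
$$
|g|+w(e')\leq w(e)\quad\text{whenever $ge'$ occurs in $\partial e$.}
$$

\begin{Prop}
\label{prop linear}
Let $G$ be finitely generated. Assume that the trivial module $\Q$ has
a based free resolution $P$ with a weight such that
$w(e)\leq c\deg e$ for some integer $c\geq 1$ and all $e$. Then
$\cd_\Q G$ is finite.
\end{Prop}

\begin{proof}
Let $\varepsilon$ be the augmentation of $P$, and let
$s(g_0,\dots,g_j)=(1,g_0,\dots,g_j)$ be the usual contraction of $B$.
Define an equivariant map $\theta\colon P\otimes\R\to B$ on the basis
by $\theta(e)=\varepsilon(e)\cdot(1)$ in degree zero and
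$\theta(e)=s\theta(\partial e)$ in positive degrees. It is an
augmentation preserving chain map. If $\tau$ has first vertex $1$, then
$\ell(s(g\tau))=|g|+\ell(\tau)$. So by induction $\theta(e)$ is a
combination of simplices with first vertex $1$ and length at most
$w(e)$.

Take $n$ and $\phi$ from Theorem~\ref{thm vanishing}. The composite
$\phi\theta$ is an augmentation preserving map of free resolutions,
hence a homotopy equivalence, and it is zero in degree $n$. Therefore
$H^n(G;M)=0$ for every $\R G$-module $M$. A $\Q G$-module $M$ is a
direct summand of $M\otimes_\Q\R$, so $\cd_\Q G<n$.
\end{proof}

The next lemma, in the spirit of Wall's construction~\cite{Wall}, says
that twisting by a complex of coefficients costs no weight. Tensor
products are over $\Q$, with the diagonal action. Let $K$ be a complex
of $\Q G$-modules and fix a homogeneous $\Q$-basis of its homology $H$.
For a based complex $P$, we write $H\odot P$ for the free graded
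$\Q G$-module on symbols $v\odot e$ of degree $\deg v+\deg e$, where
$v$ and $e$ run through the bases of $H$ and $P$.

\begin{Lem}
\label{lem twist}
One can assign to each based complex $P$ a differential on $H\odot P$
and a quasi-isomorphism of $\Q G$-complexes
$\iota\colon H\odot P\to K\otimes P$ with the following properties:
\begin{itemize}
\item[(a)] they are compatible with inclusions of subcomplexes spanned
by subsets of the basis,
\item[(b)] if $w$ is a weight on $P$, then $v\odot e\mapsto w(e)$ is a
weight on $H\odot P$.
\end{itemize}
\end{Lem}

\begin{proof}
Choose once and for all a $\Q$-linear strong deformation retraction of
$K$ onto $H$, given by $i\colon H\to K$, $p\colon K\to H$, and $h$,
with $pi=1$ and $ip-1=\partial h+h\partial$. Write the differential of
$K\otimes P$ as $\partial_0+\delta$, where
$\partial_0=\partial\otimes1$ and $\delta=\pm1\otimes\partial$. As a
vector space, $K\otimes P$ is the direct sum of the subspaces
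$K\otimes ge$. The formulas
\begin{gather*}
I\bigl(g(v\odot e)\bigr)=g\,i(v)\otimes ge,\qquad
\Pi(y\otimes ge)=g\bigl(p(g^{-1}y)\odot e\bigr),\\
S(y\otimes ge)=g\,h(g^{-1}y)\otimes ge
\end{gather*}
define an equivariant strong deformation retraction of
$(K\otimes P,\partial_0)$ onto $H\odot P$ with zero differential. The
map $S\delta$ lowers the degree in $P$, so it is locally nilpotent. By
the homological perturbation lemma~\cite{Brown},
$$
\partial=\sum_{r\geq0}\Pi\,\delta\,(S\delta)^rI
\qquad\text{and}\qquad
\iota=\sum_{r\geq0}(S\delta)^rI
$$
are a differential on $H\odot P$ and a homotopy equivalence from
$(H\odot P,\partial)$ to $K\otimes P$. Property (a) is visible on these
formulas.

For (b), observe that $I$, $\Pi$, and $S$ preserve the label $ge$,
while $\delta$ replaces it by labels $gg'e'$ with $g'e'$ occurring in
$\partial e$. So if $g(v'\odot e')$ occurs in $\partial(v\odot e)$,
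there are basis elements $e=e_0,e_1,\dots,e_k=e'$ and a factorization
$g=g_1\cdots g_k$ such that $g_je_j$ occurs in $\partial e_{j-1}$.
Adding the $k$ inequalities gives $|g|+w(e')\leq w(e)$.
\end{proof}

Recall that $G$ is of \emph{type $FP$ over $\Q$} if $\Q$ has a finite
resolution by finitely generated projective $\Q G$-modules.

\begin{Thm}
\label{thm groups}
Let $Y\to X$ be a connected regular covering, with group $G$, of a
finite complex of dimension $m$. Assume that $H_*(Y;\Q)$ is finite
dimensional, with top degree $d$. Then $G$ is of type $FP$ over $\Q$
and $\cd_\Q G\leq m-d$.
\end{Thm}

\begin{proof}
The group $G$ is a quotient of $\pi_1X$, so it is finitely generated.
Let $C$ be the rational cellular chain complex of $Y$, a based complex
with a finite basis. Let $K$ be the kernel of its augmentation. The
homology $H=\widetilde H_*(Y;\Q)$ of $K$ is finite dimensional and lies
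in positive degrees.

\emph{The resolution.} For a based complex $P$ with an augmentation
$\varepsilon\colon P\to\Q$, consider the composite
$$
\alpha\colon H\odot P\stackrel{\iota}{\longrightarrow}K\otimes P
\stackrel{1\otimes\varepsilon}{\longrightarrow}K\subset C.
$$
Its mapping cone $\Phi(P)=C\oplus(H\odot P)[1]$ is again a based
complex, augmented through $C$. Put $P^0=0$ and $P^{t+1}=\Phi(P^t)$. By
Lemma~\ref{lem twist}(a) and induction, $P^t$ is a subcomplex of
$P^{t+1}$ spanned by part of the basis. From now on $P$ denotes the
union, which satisfies $P=\Phi(P)$. Its basis consists of the elements
$$
v_1\odot(v_2\odot\cdots(v_t\odot e)\cdots),\qquad t\geq0,
$$
where $e$ is a basis element of $C$. Such an element has degree
$\deg e+\sum(\deg v_i+1)$, which is at least $\deg e+2t$. In particular
there are finitely many in each degree.

Let $\bar P$ be the kernel of the augmentation of $P$. It is the cone
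of $\alpha\colon H\odot P\to K$. Hence it is quasi-isomorphic to the
cone of the surjection $K\otimes P\to K$, and so to
$(K\otimes\bar P)[1]$. This gives
$$
H_j(\bar P)\cong\bigoplus_{k\geq1}H_k\otimes H_{j-1-k}(\bar P),
$$
and $\bar P$ is acyclic by induction on $j$. Thus $P$ is a resolution
of $\Q$ by finitely generated free modules.

\emph{The weight.} Let $c_1\geq1$ be an integer bounding the lengths of
the group elements which occur in the differential of $C$. Then
$w(e)=c_1\deg e$ is a weight on $C$. The map
$\alpha\colon H\odot P\to C$ vanishes in degrees greater than $m$,
hence on all but finitely many basis elements. So there is an integer
$c_2$ such that $|g|+w(e')\leq c_2$ whenever $ge'$ occurs in the image
under $\alpha$ of a basis element. We extend $w$ to $P$ by the rule
$$
w(v\odot e)=w(e)+c_2 .
$$
Assume that $w$ is a weight on $P^t$, and let $e$ be a basis element of
$P^t$. The differential of $v\odot e$ in $P^{t+1}$ has a component in
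$C$, where the required inequality holds by the choice of $c_2$. It
also has a component in $H\odot P^t$, where the inequality holds by
Lemma~\ref{lem twist}(b). So $w$ is a weight on $P^{t+1}$, and by
induction on $P$. The weight of a basis element is at most $c_1+c_2$
times its degree. By Proposition~\ref{prop linear} the dimension
$r=\cd_\Q G$ is finite, and therefore $G$ is of type $FP$ over $\Q$.

\emph{The bound.} Choose a $\Q G$-module $M$ with $H^r(G;M)\neq0$ and
put $V=H_d(Y;\Q)$. In the spectral sequence
$$
E_2^{s,t}=H^s\bigl(G;\Hom_\Q(H_t(Y;\Q),M\otimes V)\bigr)
\Longrightarrow H^{s+t}(X;M\otimes V),
$$
the corner term $E_2^{r,d}=H^r(G;M\otimes\End V)$ survives. It is
non-zero, because the trace splits the inclusion $\Q\subset\End V$.
Hence $r+d\leq m$.
\end{proof}

\begin{Ex}
A group which acts freely and cocompactly on a complex homotopy
equivalent to $S^d$, $d\geq1$, is of type $FP$ over $\Q$. For another
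example, let $\Gamma$ have a finite classifying space and let $N$ be a
normal subgroup with finite dimensional rational homology. Applying the
theorem to $BN\to B\Gamma$, we find that $\Gamma/N$ is of type $FP$
over $\Q$. In particular, if $N\cong\Z$ is central, the rational Euler
class of the extension is nilpotent.
\end{Ex}

\section{Universal covers of finite complexes}
\label{sec covers}

We now examine universal covers whose homology is rational. The
arguments of this section are of a classical kind, and it is
Theorem~\ref{thm groups} which frees them from any assumption on the
fundamental group.

We use two facts about the rational category $\cat_0$ of simply
connected spaces, which is bounded above by the dimension. The first is
the Mapping Theorem: if $Z\to Y$ is injective on rational homotopy
groups, then $\cat_0Z\leq\cat_0Y$. It requires no finite type
hypothesis, see \cite{FL} and \cite[\S28]{FHT}. The second is that if
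$\pi_*Z\otimes\Q$ is finite dimensional and $\cat_0Z$ is finite, then
$$
\dim\pi_{\rm even}Z\otimes\Q\leq\dim\pi_{\rm odd}Z\otimes\Q
\leq\cat_0Z,
$$
see \cite[\S32]{FHT}.

\begin{Lem}
\label{lem elliptic}
Let $Y$ be a simply connected complex of finite dimension $m$ such that
$\pi_nY\otimes\Q=0$ for all large $n$. Then $H_*(Y;\Q)$ is finite
dimensional.
\end{Lem}

\begin{proof}
It is enough to show that each $\pi_jY\otimes\Q$ is finite dimensional,
since the rational homology of $Y$ is then of finite type. Suppose not,
and let $j$ be the largest degree for which $A=\pi_jY\otimes\Q$ is
infinite dimensional. Choose a subspace $V\subset A$ of dimension
$2m+1$. Let $Z$ be the homotopy fiber of the canonical map from the
$(j-1)$-connected cover of $Y_\Q$ to $K(A/V,j)$. Then $Z$ is simply
connected, $\pi_jZ=V$, and $\pi_*Z$ is finite dimensional. The map
$Z\to Y_\Q$ is injective on homotopy groups, so $\cat_0Z\leq m$. The
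second fact above gives $\dim V\leq2m$, a contradiction.
\end{proof}

Together with Theorem~\ref{thm groups}, this shows that the higher
rational homotopy groups of a finite complex put a constraint on its
fundamental group.

\begin{Cor}
Let $X$ be a connected finite complex with $\pi_nX\otimes\Q=0$ for all
large $n$. Then $\pi_1X$ is of type $FP$ over $\Q$. \hfill{\qed}
\end{Cor}

\begin{Prop}
\label{prop rational}
Let $X$ be a connected finite complex with universal cover
$\widetilde X$. If $\widetilde H_*(\widetilde X;\Z)$ is a finite
dimensional rational vector space, then $X$ is aspherical.
\end{Prop}

\begin{proof}
Write $G=\pi_1X$ and $H_t=H_t(\widetilde X;\Z)$. If $X$ is not
aspherical, there is a largest $d>0$ with $H_d\neq0$. By
Theorem~\ref{thm groups} there is also a largest $r\geq0$ such that
$H_r(G;V)\neq0$ for some finite dimensional rational representation
$V$. Fix such a $V$ and put $W=V\otimes H_d^*$. Then $V$ is a direct
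summand of $H_d\otimes W$, so $H_r(G;H_d\otimes W)\neq0$.

As $G$ is finitely generated, the span $M$ of a basis of $W$ over
$\Lambda=\Z[1/k]$ is stable under $G$ for a suitable integer $k\geq 1$.
Consider the spectral sequence of $\Lambda$-modules
$$
E^2_{s,t}=H_s(G;H_t\otimes_\Z M)\Longrightarrow H_{s+t}(X;M).
$$
For $t>0$ we have $H_t\otimes_\Z M=H_t\otimes_\Q W$, a finite
dimensional rational representation. Hence $E^2_{r,d}$ is a non-zero
rational vector space, and $E^2_{s,t}=0$ for $s>r$ and $t>0$. For $s>r$
the group $E^2_{s,0}$ is torsion, since
$E^2_{s,0}\otimes\Q=H_s(G;W)=0$.

The differentials which leave the position $(r,d)$ end in rows $t>d$,
so they vanish. Those which arrive there start from torsion groups, so
they vanish too. Thus $E^2_{r,d}$ is a subquotient of $H_{r+d}(X;M)$.
But $X$ is finite, so this module is finitely generated over the
noetherian ring $\Lambda$, and a non-zero rational vector space is not.
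\end{proof}

\section{Homotopy groups of finite complexes}
\label{sec homotopy}

It remains to combine the previous section with what is known at each
prime. The following theorem has no finite type hypothesis, which
allows us to apply it to universal covers.

\begin{Thm}\cite[Theorem~1]{MN}
\label{thm MN}
Let $Y$ be a simply connected space and $p$ a prime. Assume that
$H_n(Y;\F_p)$ is non-zero for some $n>0$ and zero for all large $n$.
Then $\pi_nY$ contains an element of order $p$ for infinitely many~$n$.
\hfill{\qed}
\end{Thm}

\begin{Thm}
\label{thm main}
Let $X$ be a connected finite $CW$-complex. Then $X$ is aspherical or
has infinitely many non-trivial homotopy groups. More precisely,
exactly one of the following holds:
\begin{itemize}
\item[(1)] $X$ is aspherical,
\item[(2)] for some prime $p$, infinitely many homotopy groups of $X$
contain $p$-torsion,
\item[(3)] the groups $\pi_nX$, $n\geq 2$, are rational vector spaces,
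infinitely many of them are non-zero, and $H_*(\widetilde X;\Q)$ is
infinite dimensional.
\end{itemize}
\end{Thm}

\begin{proof}
The three cases exclude one another. If
$\widetilde H_*(\widetilde X;\F_p)\neq0$ for some prime $p$, then (2)
holds by Theorem~\ref{thm MN}. Otherwise multiplication by every prime
is bijective on $\widetilde H_*(\widetilde X;\Z)$, which is therefore a
rational vector space. Since $\widetilde X$ is simply connected, its
homotopy groups are rational vector spaces as well. If
$H_*(\widetilde X;\Q)$ is finite dimensional, (1) holds by
Proposition~\ref{prop rational}. If it is not, Lemma~\ref{lem elliptic}
shows that infinitely many homotopy groups are non-zero, and (3) holds.
\end{proof}

\begin{Cor}
A connected finitely dominated space, for instance a compact connected
manifold, is aspherical as soon as its homotopy groups vanish in all
large degrees.
\end{Cor}

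\begin{proof}
Its product with a circle has the homotopy type of a finite
complex~\cite{Mather}, and has the same higher homotopy groups.
\end{proof}

\begin{Ex}
Let $G$ be a group with a finite classifying space, and let $N$ be a
perfect subgroup which is the normal closure of finitely many elements.
The plus construction $BG^+$ with respect to $N$ is a finite complex.
So it is a $K(G/N,1)$ or has infinitely many non-trivial homotopy
groups. This is an integral counterpart of the alternative
of~\cite{CCS}, with no condition on $G/N$.
\end{Ex}

Both halves of the finiteness assumption in Theorem~\ref{thm main} are
needed: $K(\Q,3)$ is finite dimensional, and $\mathbb CP^\infty$ has
finite skeleta. The prime in case (2) cannot be prescribed, as Moore
spaces show. What our argument leaves open is case (3), that is,
whether a finite complex which is not aspherical can have a universal
cover with trivial mod $p$ homology at every prime.

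\begin{thebibliography}{99}

\bibitem{Ber} A.~Bernshteyn, \emph{Measurable versions of the Lov\'asz
Local Lemma}, Adv. Math. \textbf{353} (2019), 153--223.

\bibitem{BY} A.~Bernshteyn and J.~Yu, \emph{Large-scale geometry of
Borel graphs of polynomial growth}, preprint, 2023.

\bibitem{BS} S.~Braun and R.~Sauer, \emph{Volume and macroscopic scalar
curvature}, Geom. Funct. Anal. \textbf{31} (2021), 1321--1376.

\bibitem{Brown} R.~Brown, \emph{The twisted Eilenberg-Zilber theorem},
Simposio di Topologia (Messina, 1964), Oderisi, Gubbio, 1965, 33--37.

\bibitem{Cas} C.~Casacuberta, \emph{On Postnikov pieces of finite
dimension}, Collect. Math. \textbf{49} (1998).

\bibitem{CCS} N.~Castellana, J.~A. Crespo, and J.~Scherer, \emph{On the
homotopy groups of $p$-completed classifying spaces},
arXiv:math/0507139.

\bibitem{DW} W.~G. Dwyer and C.~W. Wilkerson, \emph{Spaces of null
homotopic maps}, Ast\'erisque \textbf{191} (1990), 97--108.

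\bibitem{FHT} Y.~F\'elix, S.~Halperin, and J.-C. Thomas, \emph{Rational
homotopy theory}, Graduate Texts in Mathematics 205, Springer, 2001.

\bibitem{FL} Y.~F\'elix and J.-M. Lemaire, \emph{On the mapping theorem
for Lusternik-Schnirelmann category}, Topology \textbf{24} (1985),
41--43.

\bibitem{Gromov} M.~Gromov, \emph{Volume and bounded cohomology}, Publ.
Math. IH\'ES \textbf{56} (1982), 5--99.

\bibitem{Guth} L.~Guth, \emph{Volumes of balls in Riemannian manifolds
and Uryson width}, J. Topol. Anal. \textbf{9} (2017), 195--219.

\bibitem{LS} J.~Lannes and L.~Schwartz, \emph{\`A propos de conjectures
de Serre et Sullivan}, Invent. Math. \textbf{83} (1986), 593--603.

\bibitem{Mather} M.~Mather, \emph{Counting homotopy types of
manifolds}, Topology \textbf{4} (1965), 93--94.

\bibitem{MN} C.~A. McGibbon and J.~A. Neisendorfer, \emph{On the
homotopy groups of a finite dimensional space}, Comment. Math. Helv.
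\textbf{59} (1984), 253--257.

\bibitem{MPX} G.~L. Miller, R.~Peng, and S.~C. Xu, \emph{Parallel graph
decompositions using random shifts}, Proceedings of SPAA 2013,
196--203.

\bibitem{Miller} H.~Miller, \emph{The Sullivan conjecture on maps from
classifying spaces}, Ann. of Math. \textbf{120} (1984), 39--87.

\bibitem{MiT} G.~Mislin and O.~Talelli, \emph{On groups which act
freely and properly on finite dimensional homotopy spheres}, London
Math. Soc. Lecture Note Ser. 275, 2000, 208--228.

\bibitem{MoT} R.~A. Moser and G.~Tardos, \emph{A constructive proof of
the general Lov\'asz Local Lemma}, J. ACM \textbf{57} (2010), Art.~11.

\bibitem{Nab} A.~Nabutovsky, \emph{Linear bounds for constants in
Gromov's systolic inequality and related results}, Geom. Topol.
\textbf{26} (2022), 3123--3142.

\bibitem{Pap} P.~Papasoglu, \emph{Uryson width and volume}, Geom.
Funct. Anal. \textbf{30} (2020), 574--587.

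\bibitem{Serre} J.-P. Serre, \emph{Cohomologie modulo $2$ des complexes
d'Eilenberg-MacLane}, Comment. Math. Helv. \textbf{27} (1953),
198--232.

\bibitem{Tal} O.~Talelli, \emph{Periodicity in group cohomology and
complete resolutions}, Bull. London Math. Soc. \textbf{37} (2005),
547--554.

\bibitem{Wall} C.~T.~C. Wall, \emph{Resolutions for extensions of
groups}, Proc. Cambridge Philos. Soc. \textbf{57} (1961), 251--255.

\end{thebibliography}

\end{document}
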